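\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\sem}[1]{[\![#1]\!]}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\Lu}{\mathbf{L}_{\mathrm u}}
\newcommand{\Lr}{\mathbf{L}_{\mathrm r}}
\newcommand{\srt}{\mathrm{s}}
\newcommand{\Esc}{\mathsf{Esc}}
\newcommand{\Goal}{\mathsf{Goal}}
\newcommand{\No}{\mathsf{No}}
\newcommand{\esc}{\mathsf{esc}}
\newcommand{\Mod}{\mathfrak{M}}
\newcommand{\HA}{\mathsf{HA}}
\newcommand{\PA}{\mathsf{PA}}
\newcommand{\MA}{\mathsf{MA}}
\newcommand{\MP}{\mathsf{MP}}
\newcommand{\ECT}{\mathsf{ECT}_0}

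\title{The Propositional Logic of Realizability Is Undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A model of computation determines a logic, consisting of the principles for which some program is evidence. For Kleene's model it has been known since 1953 that even the propositional part of this logic is stronger than intuitionistic logic, yet its decision problem has remained open. This paper shows that the logic is undecidable. We translate finite systems of first-order Horn rules with existential conclusions into propositional formulas. An inconsistent system yields a single program that realizes its formula under every valuation, and a consistent system yields an arithmetical instance that no program realizes. The result therefore covers all the standard definitions of propositional realizability at once, including validity in the effective topos. The realizers use dovetailing to implement a control effect, throwing a result out of a callback, inside the pure model. The same formulas show that the propositional logics of Markov arithmetic, of realizability relative to any total oracle, and of function realizability are undecidable.
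\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A program can realize a formula that has no constructive proof. Let $D$ be $\neg p\vee\neg q$, and consider
\[
\bigl((\neg\neg D\to D)\to(\neg\neg D\vee\neg D)\bigr)\to(\neg\neg D\vee\neg D).
\]
Given a realizer of the hypothesis, apply it to two constant functions, one choosing $\neg p$ and one choosing $\neg q$, and run both calls in parallel. If $D$ holds, one of the calls is legitimate and answers $\neg\neg D$. If $D$ fails, both are legitimate and answer $\neg D$. So we may answer $\neg\neg D$ as soon as one call does, and $\neg D$ once both do. This is Rose's formula~\cite{Rose}, which is not provable in intuitionistic logic. Its realizer makes calls without knowing which of them are legitimate, and relies on being able to interleave them. This paper is about how much reasoning that ability supports.

The question underlies the study of effectful realizability. A monadic core generates an evidenced frame, and hence a program logic~\cite{EF,MCA}. Castro, Cohen, Grunfeld and Miquey show how a simulation between cores transports entailments together with their evidence~\cite{CCGM}. To know what a change of effect preserves or adds, one would like to know which principles the source core realizes in the first place. This is unknown even for Kleene's core~\cite{Kleene}, and even for propositional principles. Many realizable formulas have been found since Rose's, but no decision procedure and no complete calculus. Plisko's survey~\cite{PliskoSurvey} describes this history and the open problems.

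We show that there is no decision procedure. Realizability of a propositional formula has several definitions. The strongest asks for one realizer that works for all sets of numbers substituted for the variables, and gives a logic $\Lu$. The weakest asks that every arithmetical instance be realizable, and gives a logic $\Lr\supseteq\Lu$. Our central result treats them together.

\begin{theorem}\label{thm:main}
The halting problem is many-one reducible to every set of formulas $\mathbf L$ with $\Lu\subseteq\mathbf L\subseteq\Lr$. In particular, $\Lu$ and $\Lr$ are undecidable.
\end{theorem}

The proof finds a first-order structure inside a propositional formula. A realizer does not know the valuation under which it is run. The valuations that agree with what it has observed behave like the elements of a many-sorted structure, and a number that realizes a variable under several of them behaves like a fact relating those elements. Suitable hypotheses force this structure to obey given rules. If the rules are contradictory, a realizer can find an answer that is correct under all the remaining valuations. If they have a model, an opponent can always keep a valuation in reserve that defeats the answer.

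\paragraph{Contributions}
This paper:
\begin{itemize}
\item associates a propositional formula $\varphi_\Theta$ with every finite system $\Theta$ of many-sorted existential Horn rules;
\item establishes an exact \emph{correspondence}: $\Theta$ is inconsistent if and only if $\varphi_\Theta\in\Lu$, if and only if $\varphi_\Theta\in\Lr$;
\item deduces that propositional realizability, and with it the propositional logic of the effective topos, is undecidable;
\item extends the result to Markov arithmetic, to total oracles and to function realizability.
\end{itemize}
Our lower bound is $\Sigma^0_1$-hardness. We do not settle whether these logics are recursively enumerable.

\paragraph{Outline}
Section~\ref{sec:overview} previews the realizer on a system of three rules. Section~\ref{sec:prelim} recalls propositional realizability, and Section~\ref{sec:rules} defines rule systems and their formulas. Section~\ref{sec:corr} establishes the correspondence, and Section~\ref{sec:undec} derives the undecidability results. Section~\ref{sec:related} discusses related work and Section~\ref{sec:conc} concludes. The constructions are given in the body, and most of their verifications in the appendix.

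\section{A Worked Example: Throwing a Result Out of a Callback}\label{sec:overview}

We preview the construction on a small inconsistent system: some element of sort $1$ satisfies $A$, some element of sort $2$ satisfies $B$, and no two such elements exist together.

\paragraph{Modes}
Take variables $p_1,p_2,p_3$, where $3$ is an auxiliary sort. A first hypothesis says that if any of them holds then exactly one does, and that a given computation eventually reveals which. We call that index the \emph{mode}. The goal is
\[
(p_1\to z)\vee(p_2\to z)\vee(p_3\to z).
\]
Once the mode is revealed the goal is easy, since any other disjunct is vacuous. If no $p_\ell$ holds, every disjunct is vacuous, but the revealing computation may run forever. So a realizer must be able to answer without learning the mode, and its answer must remain correct if a mode is revealed later.

\paragraph{Tokens}
The relations $A$ and $B$ become formulas $A^*$ and $B^*$, whose realizers we call \emph{tokens}. Every number realizes $A^*$ in modes $2$ and $3$, and every number realizes $B^*$ in modes $1$ and $3$. The three rules become the hypotheses
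\begin{align*}
H_1&:\quad (A^*\to\neg p_1\vee\neg p_3)\to\neg p_3\vee(p_1\to z),\\
H_2&:\quad (B^*\to\neg p_2\vee\neg p_3)\to\neg p_3\vee(p_2\to z),\\
H_3&:\quad A^*\wedge B^*\to\neg p_1\vee\neg p_2 .
\end{align*}
Suppose that $H_3$, applied to arbitrary numbers $a$ and $b$, answers $\neg p_1$. Then $a$ is not a token in mode $1$. This conclusion does not require $b$ to come from a legitimate source, because in mode $1$ any $b$ will do.

\paragraph{Callbacks}
A natural deduction proof would apply $H_1$ to receive $a$, apply $H_2$ to receive $b$, and then apply $H_3$. It gets stuck when $H_3$ answers $\neg p_1$. That answer is needed by the outer callback, and the inner callback has no way to return it. With exceptions we would throw it outwards.

\paragraph{Search}
Kleene's core has no exceptions, but the outer callback can search all numbers $b$ for one on which $H_3$ answers $\neg p_1$. In parallel it calls $H_2$, with a callback that answers $\neg p_2$ when $H_3$ does and otherwise waits for the mode. Under a valuation with a mode, this callback is total. Under a valuation without one, either the search succeeds or the callback is total. If $H_2$ returns an answer to the goal, it is thrown past $H_1$ in the same way, by a search over all $a$. The general realizer nests one such race for each step of a refutation.

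\section{Preliminaries: Propositional Realizability}\label{sec:prelim}

We reason classically. We write $e\cdot n$ for the result of running the program with index $e$ on $n$, and $\pair ab$ for a computable pairing. Kleene's core has the numbers as codes, partiality as its effect and total correctness as its modality. Its propositions are the sets $A\subseteq\N$, with
\begin{align*}
A\wedge B&=\{\pair ab\mid a\in A,\ b\in B\}, &
A\vee B&=\{\pair 0a\mid a\in A\}\cup\{\pair 1b\mid b\in B\},\\
A\to B&=\{e\mid \forall a\in A.\ e\cdot a\text{ is defined and lies in }B\}, &
\bot&=\emptyset .
\end{align*}
Thus $\neg A=A\to\bot$ is $\N$ if $A$ is empty, and is empty otherwise. A \emph{valuation} $\nu$ assigns a set to each variable, and so a set $\sem\varphi_\nu$ of \emph{realizers} to each formula $\varphi$.

We treat a realizer of a finite conjunction as a tuple. We treat a realizer of a finite disjunction $\bigvee_{\ell\in I}A_\ell$ as a pair $\pair\ell a$ with $a\in A_\ell$, and call $\ell$ its \emph{tag}. Fixed programs convert between these formats and nested binary ones. The empty conjunction is $\neg\bot$ and the empty disjunction is $\bot$.

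\begin{definition}[Realizable formulas]
A formula $\varphi$ is \emph{uniformly realizable} if some number lies in $\sem\varphi_\nu$ for every $\nu$. It is \emph{realizable} if, whenever formulas of arithmetic are substituted for its variables, the universal closure of the result is realizable in the sense of~\cite{Kleene}. The sets of these formulas are $\Lu$ and $\Lr$ respectively.
\end{definition}

The intermediate notions in the literature ask that a realizer of each arithmetical instance be computable from the instance, or independent of it~\cite{PliskoSurvey}. We call a family of valuations $(\nu_w)_{w\in\N}$ \emph{arithmetical} if the relation $t\in\nu_w(p)$ between $t$ and $w$ is arithmetical for each variable $p$.

\begin{lemma}\label{lem:arith}
We have $\Lu\subseteq\Lr$. If $\varphi\in\Lr$ and $(\nu_w)_w$ is an arithmetical family, then there is $e$ with $e\cdot w\in\sem\varphi_{\nu_w}$ for all $w$.
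\end{lemma}

To \emph{race} finitely or countably many computations is to dovetail them in a fixed order and return the first output produced. A race is a deterministic partial computable procedure, and it halts if any of its branches produces an output. A branch that reads a value of an unexpected shape, such as a tag outside the expected range, produces nothing.

\section{Rule Systems and Their Formulas}\label{sec:rules}

We first describe the first-order problem, and then its propositional translation.

\subsection{Rule Systems}

Fix a finite set $\Lambda\subseteq\N$ of at least two \emph{sorts}, and one variable $x_\ell$ for each sort $\ell$. A \emph{relation symbol} $R$ has a nonempty set of sorts $\srt(R)\subseteq\Lambda$ and one argument of each sort in $\srt(R)$. We also write $R$ for the atom with arguments $x_\ell$, $\ell\in\srt(R)$. A finite list $A$ of symbols stands for the conjunction of their atoms, and $\srt(A)$ is the union of their sets of sorts.

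\begin{definition}[Rule system]
A \emph{rule system} $\Theta$ is a finite set of rules of the following two kinds.
\begin{description}
\item[Generating rule] A tuple $(I,m,A,B)$ with $\emptyset\neq I\subseteq\Lambda$, $m\in\Lambda\setminus I$, $\srt(A)\subseteq I$ and $\srt(B)\subseteq\srt(A)\cup\{m\}$. It stands for $\forall (x_\ell)_{\ell\in I}.\,(A\to\exists x_m.\,B)$.
\item[Constraint] A list $A$ such that $I=\srt(A)$ has at least two elements. It stands for $\forall(x_\ell)_{\ell\in I}.\,\neg A$.
\end{description}
A \emph{model} $\Mod$ of $\Theta$ interprets every sort by $\N$, and every symbol by a relation $R^\Mod\subseteq\N^{\srt(R)}$, so that all the rules hold. It is \emph{enumerable} if these relations are recursively enumerable.
\end{definition}

A \emph{diagram} is a finite set of sorted elements together with a finite list of \emph{facts}, each a relation symbol applied to elements of the right sorts. A rule \emph{matches} a diagram at elements $(x_\ell)_{\ell\in I}$ if the facts that $A$ asserts of these elements are in the list.

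\begin{definition}[Refutation]
A \emph{refutation} of $\Theta$ is a sequence of diagrams $D_0,\dots,D_n$ as follows. The diagram $D_0$ has one element of each sort and no facts. For $i<n$, some generating rule $(I,m,A,B)$ matches $D_i$ at elements $(x_\ell)_{\ell\in I}$, and $D_{i+1}$ adds a fresh element $x_m$ of sort $m$ and appends the facts that $B$ asserts. Finally, some constraint matches $D_n$.
\end{definition}

The next lemma is the usual completeness of the chase procedure~\cite{BV}.

\begin{lemma}\label{lem:chase}
A rule system that has a refutation has no model. A rule system that has no refutation has an enumerable model.
\end{lemma}

\subsection{The Formula of a Rule System}

We use a propositional variable $p_\ell$ for each sort, a variable $r_R$ for each relation symbol, and one further variable $z$. For $I\subseteq\Lambda$, put
\[
O_I=\neg\bigvee_{\ell\notin I}p_\ell,\qquad
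\No_I=\bigvee_{\ell\in I}\neg p_\ell,\qquad
R^*=O_{\srt(R)}\to r_R .
\]
For a list $A$, let $A^*$ be the conjunction of the formulas $R^*$ for $R$ in $A$.

\begin{definition}[The formula $\varphi_\Theta$]
Put
\[
\Esc=\neg O_\emptyset\to\bigvee_{\ell\in\Lambda}O_{\{\ell\}},\qquad\qquad
\Goal=\bigvee_{\ell\in\Lambda}(p_\ell\to z).
\]
For a generating rule $\rho=(I,m,A,B)$, put
\[
H_\rho=\bigl(A^*\wedge(B^*\to\No_{I\cup\{m\}})\bigr)\to\bigl(\No_I\vee(p_m\to z)\bigr),
\]
where the disjuncts of the conclusion are tagged by the sorts in $I\cup\{m\}$. For a constraint $\rho=A$, put $H_\rho=A^*\to\No_{\srt(A)}$. Then
\[
\varphi_\Theta=\Bigl(\Esc\wedge\bigwedge_{\rho\in\Theta}H_\rho\Bigr)\to\Goal .
\]
\end{definition}

A valuation is \emph{quiet} if every $p_\ell$ is empty. It has \emph{mode} $\ell$ if $p_\ell$ is the only nonempty one. The following facts are immediate from the definitions, and we use them without comment.
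\begin{enumerate}[label=(M\arabic*)]
\item If $\esc$ realizes $\Esc$ under a valuation that is not quiet, then the valuation has a mode, and $\esc\cdot0$ is defined and has that mode as its tag.
\item In mode $\ell$, every number realizes $R^*$ when $\ell\notin\srt(R)$.
\item In mode $\ell$, a pair $\pair ku$ with $k\in I$ realizes $\No_I$ if and only if $k\neq\ell$. Every pair with an allowed tag other than $\ell$ realizes $\Goal$, and likewise the conclusion of $H_\rho$.
\item Under a quiet valuation, every pair with an allowed tag realizes $\No_I$, and likewise $\Goal$ and the conclusion of $H_\rho$.
\end{enumerate}
The guard $O_{\srt(R)}$ has two roles. In a mode outside $\srt(R)$ it is false, so tokens may be combined freely across sorts. Under a quiet valuation it is true, so tokens are convergent and the hypotheses are able to read them.

\section{Refutations and Realizers}\label{sec:corr}

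We now relate the two levels. A refutation of $\Theta$ compiles to a uniform realizer of $\varphi_\Theta$ (soundness), and a model of $\Theta$ defeats every proposed realizer (completeness).

\subsection{From Refutations to Realizers}\label{sec:sound}

Fix a refutation $D_0,\dots,D_n$ of $\Theta$, together with the rule, the elements and the facts matched at each step. The realizer receives numbers $\esc$ and $h_\rho$ for $\rho\in\Theta$, which are parameters of all the procedures below.

An \emph{assignment} $\gamma$ for $D_i$ gives a number to each entry in its list of facts. For the rule matched in $D_i$, we write $\gamma(A)$ for the tuple of numbers given to the matched facts. If $i<n$ and $b$ is any number, read as a tuple, then $\gamma b$ is the assignment for $D_{i+1}$ that gives the components of $b$ to the new facts.

A \emph{verdict} for $D_i$ is either an element of $D_i$ or a \emph{final answer} $\pair mu$ with $m\in\Lambda$. Informally, an element $x$ as verdict says that the tokens attached to $x$ cannot all be valid in the mode of its sort.

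\begin{definition}[Verdict procedures]\label{def:verdict}
We define partial computable maps $V_i$ from assignments to verdicts, by downward recursion on $i$.

Let the constraint $\rho=A$ match $D_n$ at $(x_\ell)_{\ell\in \srt(A)}$. Then $V_n(\gamma)$ computes $h_\rho\cdot\gamma(A)$ and, if the result has tag $\ell$, returns $x_\ell$.

For $i<n$, let $\rho=(I,m,A,B)$ be the rule applied to $D_i$, at $(x_\ell)_{\ell\in I}$, with fresh element $x_m$. Call a verdict for $D_{i+1}$ \emph{local} if it is $x_\ell$ for some $\ell\in I\cup\{m\}$. Any other verdict for $D_{i+1}$ is also a verdict for $D_i$. The \emph{callback} $f_\gamma$ is an index of the program that, on input $b$, races two branches:
\begin{enumerate}[label=(f\arabic*)]
\item compute $V_{i+1}(\gamma b)$, and if it is the local verdict $x_\ell$, output $\pair\ell0$;
\item compute $\esc\cdot0$, and if it has tag $\ell$, output $\pair k0$ for the least $k\in I\cup\{m\}$ other than $\ell$.
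\end{enumerate}
Then $V_i(\gamma)$ races the following:
\begin{enumerate}[label=(V\arabic*)]
\item \emph{Call.} Compute $h_\rho\cdot\pair{\gamma(A)}{f_\gamma}$. If the result has tag $\ell\in I$, output $x_\ell$. If it is $\pair mu$, output it as a final answer.
\item \emph{Search.} For every $b\in\N$, compute $V_{i+1}(\gamma b)$, and output it if it is not local.
\end{enumerate}
\end{definition}

The search runs on arbitrary numbers $b$, most of which are not tokens. The procedures must therefore be correct on all assignments, although they need only terminate on good ones. Given a valuation, say that $\gamma$ \emph{fits} an element $x$ of sort $\ell$ if the valuation has mode $\ell$ and, for every fact $R(\dots)$ in which $x$ occurs, the number that $\gamma$ gives to that fact realizes $R^*$.

\begin{lemma}\label{lem:invariants}
Fix a valuation under which $\esc$ realizes $\Esc$ and each $h_\rho$ realizes $H_\rho$. Let $\gamma$ be an assignment for $D_i$.
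\begin{description}
\item[Correctness] Suppose that the valuation has a mode. If $V_i(\gamma)$ is an element $x$, then $\gamma$ does not fit $x$. If $V_i(\gamma)$ is a final answer, then it realizes $\Goal$.
\item[Termination] Suppose that the valuation is quiet, and that $\gamma$ gives a realizer of $R^*$ to every fact $R(\dots)$. Then $V_i(\gamma)$ is defined.
\end{description}
\end{lemma}

\begin{theorem}[Soundness]\label{thm:sound}
If $\Theta$ has a refutation, then $\varphi_\Theta\in\Lu$.
\end{theorem}

\subsection{From Models to Counterexamples}\label{sec:complete}

Fix an enumerable model $\Mod$ of $\Theta$. We define an arithmetical family of valuations in which the choice of valuation is delayed by a computation. For $w\in\N$, say that $w$ \emph{selects} $\ell\in\Lambda$ if $w\cdot0=\ell$. Let $d(w)$ be $w\cdot1$ if this is defined, and $0$ otherwise. Identifying tuples with their codes, put
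\begin{align*}
\nu_w(p_\ell)&=\begin{cases}\N&\text{if $w$ selects $\ell$,}\\ \emptyset&\text{otherwise,}\end{cases}\\
\nu_w(r_R)&=\{t\in R^\Mod\mid t_\ell=d(w)\text{ if $w$ selects a sort $\ell\in\srt(R)$}\},\\
\nu_w(z)&=\N\setminus\{d(w)\}.
\end{align*}
So $\nu_w$ is quiet if $w$ selects no sort. Otherwise it represents the element $d(w)$ of the selected sort, and its tokens are the facts of $\Mod$ about that element. The set $\nu_w(z)$ is never empty, but no number belongs to it for all $w$.

\begin{definition}[Realizers of the hypotheses]\label{def:opponent}
Let $\esc^w$ be an index of the program that ignores its input and returns $\pair{w\cdot0}0$. For a rule $\rho$, let $J$ be its set of tags, so that $J=I\cup\{m\}$ for a generating rule and $J=\srt(A)$ for a constraint. The program $h^w_\rho$ receives a tuple of tokens for $A$ and, if $\rho$ is generating, a callback $f$. It races two branches.

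The \emph{escape branch} waits until $w$ selects a sort $\ell$, and outputs $\pair k0$ for the least $k\in J$ other than $\ell$. The \emph{main branch} proceeds as follows.
\begin{enumerate}
\item For each symbol $R$ in $A$, apply its token to $0$, and wait until the result is enumerated into $R^\Mod$.
\item If two of the resulting tuples differ at some sort $\ell$, output $\pair\ell0$ for the least such $\ell$.
\item Otherwise the tuples determine numbers $(d_\ell)_{\ell\in\srt(A)}$ satisfying $A$ in $\Mod$, so $\rho$ is a generating rule. Search for $d_m$ such that $B$ holds in $\Mod$. Let $b$ consist of indices of the constant functions whose values are the tuples that $B$ asserts.
\item Compute $f\cdot b$. If its tag is $\ell\in I$, output $\pair\ell0$. If its tag is $m$, output $\pair mu$, where $u$ is an index of the constant function with value $d_m$.
\end{enumerate}
\end{definition}

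These indices are total computable functions of $w$. The main branch never consults $w$, so whatever it outputs has to be correct for all the elements that $w$ might later represent.

\begin{lemma}\label{lem:opponent}
For every $w$, under $\nu_w$, the number $\esc^w$ realizes $\Esc$ and each $h_\rho^w$ realizes $H_\rho$.
\end{lemma}

The recursion theorem now lets $w$ wait for a proposed realizer to answer, and then represent an element for which the answer is wrong.

\begin{theorem}[Completeness]\label{thm:complete}
If $\Theta$ has an enumerable model, then $\varphi_\Theta\notin\Lr$.
\end{theorem}

Theorems~\ref{thm:sound} and~\ref{thm:complete} combine with Lemmas~\ref{lem:arith} and~\ref{lem:chase} to give the correspondence.

\begin{theorem}[Correspondence]\label{thm:corr}
For every rule system $\Theta$, the following are equivalent:
\begin{enumerate}
\item $\Theta$ has no model;
\item $\Theta$ has a refutation;
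\item $\varphi_\Theta$ is uniformly realizable;
\item $\varphi_\Theta$ is realizable.
\end{enumerate}
\end{theorem}

\section{Undecidability}\label{sec:undec}

It remains to encode computation by rules. We do so, and then carry the result to formal arithmetic and to other cores.

\subsection{Counter Machines as Rule Systems}

A \emph{two-counter machine} has counters $a$ and $b$ and finitely many states, including an initial state $q_0$ and a halting state $q_h$. Every state $q\neq q_h$ carries one instruction. An \emph{increment} adds one to a given counter and goes to a state $q'$. A \emph{test} subtracts one from a given counter and goes to $q'$ if that counter is positive, and goes to $q''$ otherwise. Whether such a machine halts when started with both counters zero is $\Sigma^0_1$-complete~\cite{Minsky}.

A rule mentions at most one element of each sort, so we let consecutive values of a counter alternate between two sorts. Take four sorts $a_0,a_1,b_0,b_1$, and write $\bar\imath=1-i$ and $\bar\jmath=1-j$ for $i,j\in\{0,1\}$. The relation symbols are:
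\begin{itemize}
\item $Z^a$, with sort $a_0$, read as ``$x_{a_0}$ is zero'', and likewise $Z^b$;
\item $S^a_i$, with sorts $a_0,a_1$, read as ``$x_{a_{\bar\imath}}$ is the successor of $x_{a_i}$'', and likewise $S^b_j$;
\item $C_q^{ij}$, with sorts $a_i,b_j$, read as ``the machine reaches state $q$ with these counter values''.
\end{itemize}
The system $\Theta_M$ of a machine $M$ has the following rules, for all $i$ and $j$. We display those for instructions on $a$, and those for $b$ are symmetric.
\[
\begin{array}{l@{\qquad}r@{\;\;}c@{\;\;}l}
\text{start} & \top&\to&\exists x_{a_0}.\ Z^a\\[2pt]
 & Z^a&\to&\exists x_{b_0}.\ Z^b\wedge C^{00}_{q_0}\\[2pt]
\text{increment at }q & C_q^{ij}&\to&\exists x_{a_{\bar\imath}}.\ S^a_i\wedge C_{q'}^{\bar\imath j}\\[2pt]
\text{test at }q & C_q^{ij}\wedge S^a_{\bar\imath}&\to&\exists x_{b_{\bar\jmath}}.\ C_{q'}^{\bar\imath j}\\[2pt]
 & C_q^{0j}\wedge Z^a&\to&\exists x_{b_{\bar\jmath}}.\ C_{q''}^{0j}\\[2pt]
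\text{halt} & &&\neg\, C_{q_h}^{ij}
\end{array}
\]
In the first rule $I=\{b_0\}$, and in the other generating rules $I=\srt(A)$. The quantifiers in the test rules are vacuous, and only put these rules in the required form.

\begin{lemma}\label{lem:machine}
If $M$ halts, then $\Theta_M$ has a refutation. Otherwise $\Theta_M$ has an enumerable model.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The formula $\varphi_{\Theta_M}$ is computable from $M$. If $M$ halts, it lies in $\Lu$ by Lemma~\ref{lem:machine} and Theorem~\ref{thm:sound}. If $M$ does not halt, it lies outside $\Lr$ by Lemma~\ref{lem:machine} and Theorem~\ref{thm:complete}.
\end{proof}

In the effective topos, a quantifier over the subobject classifier $\Omega$ is interpreted by intersection over all subsets of $\N$~\cite{Hyland,vanOosten}. So $\forall\vec p:\Omega.\ \varphi$ holds there exactly when $\varphi\in\Lu$.

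\begin{corollary}
The set of propositional formulas valid in the effective topos is undecidable.
\end{corollary}

\subsection{Markov Arithmetic}

The \emph{propositional logic} of an arithmetical theory is the set of formulas all of whose arithmetical instances it proves. For Heyting arithmetic $\HA$ this is intuitionistic logic, by de Jongh's theorem, and so it is decidable (see~\cite{Troelstra}). Markov arithmetic $\MA$ extends $\HA$ by Markov's principle $\MP$ and the extended Church's thesis $\ECT$. The verification of our realizer is elementary enough to be carried out there.

\begin{theorem}\label{thm:MA}
Let $T$ be an arithmetical theory that contains $\MA$ and proves only realizable sentences. Then the propositional logic of $T$ is undecidable. In particular, this holds for $\MA$.
\end{theorem}

\subsection{Changing the Core}

Every partial combinatory algebra with a separator has a propositional logic. It consists of the formulas that one element of the separator realizes under all valuations by subsets of the algebra. The simulations of~\cite{CCGM} preserve implication only laxly, so they do not automatically transport a formula with nested implications such as $\varphi_\Theta$. Our two constructions do, however, adapt to the other classical cores. Let $K_1^X$ be Kleene's core relative to an oracle $X\subseteq\N$, and let $K_2$ be Kleene's second algebra on $\N^\N$~\cite{KV,vanOosten}.

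\begin{theorem}\label{thm:cores}
Consider $K_1^X$ for any $X\subseteq\N$, or $K_2$ with all functions as separator, or $K_2$ with the computable functions as separator. In each case $\varphi_\Theta$ belongs to the propositional logic of the core if and only if $\Theta$ has a refutation. Hence each of these logics is undecidable.
\end{theorem}

\section{Related Work}\label{sec:related}

\paragraph{Propositional realizability.}
Rose~\cite{Rose} showed that intuitionistic propositional logic is incomplete for Kleene's interpretation. Further realizable formulas are due to Ceitin, Jankov, Varpakhovskii and Plisko, among others, and are surveyed in~\cite{PliskoSurvey}. Racing calls that need not all be legitimate is the method behind the formulas of Rose and Ceitin, and we inherit it from them. What we add is a search over all possible tokens, iterated to unbounded depth, and an exact description of when it succeeds on the formulas $\varphi_\Theta$. For predicate formulas, Plisko proved that realizability is not even arithmetical~\cite{Plisko77}. That argument uses quantifiers over numbers to describe a model of arithmetic, which a propositional formula cannot do.

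\paragraph{Undecidable intermediate logics.}
Undecidable superintuitionistic calculi go back to Shehtman (see~\cite{CZ}). Their axioms are designed to encode a machine, whereas here the logic is given in advance. The closest result we know of is the recent undecidability theorem of Almeida and Knudstorp for Medvedev's logic of finite problems~\cite{AK}. It suggested to us the idea of using classically distinguishable worlds as independent coordinates of a combinatorial structure. Solutions of finite problems are total functions on finite sets, while Kleene realizers are partial and receive unbounded data. The hypothesis $\Esc$ and the verdict procedures address that difference, and our proof uses no result about Medvedev's logic.

\paragraph{Potential realizers and control.}
The quiet valuation plays the part of the potential realizers in Kreisel's modified realizability (see~\cite{Troelstra,vanOosten}): it forces termination without constraining the answer. The hypotheses $H_\rho$ express existence in continuation-passing form, as in Friedman's translation~\cite{Friedman}. Disjunctions of negated, mutually exclusive propositions are close to the voting instructions that Geoffroy studies in classical realizability~\cite{Geoffroy}.

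\paragraph{Effects and transport.}
Evidenced frames~\cite{EF}, monadic cores~\cite{MCA} and simulations~\cite{CCGM} describe how the logic of a model depends on its effects. Our result limits what such a description can decide. Each $\varphi_\Theta$ is a classical tautology, since $\Esc$ allows at most one $p_\ell$ to hold. It is therefore valid after the double-negation change of effect considered in~\cite{CCGM}. By Theorem~\ref{thm:main}, it is undecidable whether a propositional principle valid after that change was already realized before it.

\section{Conclusion}\label{sec:conc}

This paper shows that Kleene's core supports enough propositional reasoning to express the inconsistency of arbitrary rule systems. Dovetailing lets a realizer combine tokens received in separate callbacks, and throw the outcome to the callback that needs it. The recursion theorem lets any model of the rules defeat it. The two constructions match exactly, so every notion of propositional realizability between the uniform and the arithmetical one is undecidable.

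Two questions remain. The first is whether $\Lu$ or $\Lr$ is recursively enumerable. Our formulas are realizable only when a finite refutation exists, so they cannot rule this out. The second is which effects preserve undecidability. The verdict procedures depend on running an illegitimate call without harm, and it would be interesting to determine the propositional logic of cores in which such a call can be fatal.

\begin{thebibliography}{99}

\bibitem{AK} R.~N. Almeida and S.~B. Knudstorp. Medvedev logic is undecidable. Preprint, 2026.

\bibitem{BV} C.~Beeri and M.~Y. Vardi. A proof procedure for data dependencies. \emph{Journal of the ACM} 31(4):718--741, 1984.

\bibitem{CCGM} F.~Castro, L.~Cohen, A.~Grunfeld and \'E.~Miquey. Evidence-carrying transport across effects. arXiv:2611.18147, 2026.

\bibitem{CZ} A.~Chagrov and M.~Zakharyaschev. \emph{Modal Logic}. Oxford University Press, 1997.

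\bibitem{MCA} L.~Cohen, A.~Grunfeld, D.~Kirst and \'E.~Miquey. From partial to monadic: combinatory algebra with effects. In \emph{FSCD 2025}, LIPIcs 337, 14:1--14:22, 2025.

\bibitem{EF} L.~Cohen, \'E.~Miquey and R.~Tate. Evidenced frames: a unifying framework broadening realizability models. In \emph{LICS 2021}.

\bibitem{Friedman} H.~Friedman. Classically and intuitionistically provably recursive functions. In \emph{Higher Set Theory}, Lecture Notes in Mathematics 669, 21--27. Springer, 1978.

\bibitem{Geoffroy} G.~Geoffroy. Classical realizability as a classifier for nondeterminism. In \emph{LICS 2018}.

\bibitem{Hyland} J.~M.~E. Hyland. The effective topos. In \emph{The L.~E.~J.~Brouwer Centenary Symposium}, 165--216. North-Holland, 1982.

\bibitem{Kleene} S.~C. Kleene. On the interpretation of intuitionistic number theory. \emph{Journal of Symbolic Logic} 10(4):109--124, 1945.

\bibitem{KV} S.~C. Kleene and R.~E. Vesley. \emph{The Foundations of Intuitionistic Mathematics}. North-Holland, 1965.

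\bibitem{Minsky} M.~L. Minsky. \emph{Computation: Finite and Infinite Machines}. Prentice-Hall, 1967.

\bibitem{vanOosten} J.~van Oosten. \emph{Realizability: An Introduction to its Categorical Side}. Elsevier, 2008.

\bibitem{Plisko77} V.~E. Plisko. The nonarithmeticity of the class of realizable predicate formulas. \emph{Mathematics of the USSR-Izvestiya} 11(3):453--471, 1977.

\bibitem{PliskoSurvey} V.~E. Plisko. A survey of propositional realizability logic. \emph{Bulletin of Symbolic Logic} 15(1):1--42, 2009.

\bibitem{Rose} G.~F. Rose. Propositional calculus and realizability. \emph{Transactions of the American Mathematical Society} 75:1--19, 1953.

\bibitem{Troelstra} A.~S. Troelstra, editor. \emph{Metamathematical Investigation of Intuitionistic Arithmetic and Analysis}. Lecture Notes in Mathematics 344. Springer, 1973.

\end{thebibliography}

\appendix
\section{Appendix}

\subsection{Proofs from Section~\ref{sec:prelim}}

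\begin{proof}[Proof of Lemma~\ref{lem:arith}]
Fix an arithmetical instance of $\varphi$. For each choice of values for its free variables, the sets of realizers of the substituted formulas form a valuation. A uniform realizer of $\varphi$ realizes the instance for all these values, so a constant function realizes its universal closure. Hence $\Lu\subseteq\Lr$.

Now let $\varphi\in\Lr$. For each variable $p$ of $\varphi$, choose a negative formula $N_p(w,t)$, that is, one built from equations by $\wedge$, $\to$ and $\forall$, which defines $t\in\nu_w(p)$ in the standard model. A negative sentence is realizable if and only if it is true~\cite[\S3.2]{Troelstra}. So for each $w$, the realizers of $\exists t.\,\neg\neg N_p(w,t)$ form the set
\[
\nu'_w(p)=\{\pair ts\mid t\in\nu_w(p),\ s\in\N\}.
\]
Substituting these formulas into $\varphi$ gives $e'$ with $e'\cdot w\in\sem\varphi_{\nu'_w}$ for all $w$. The maps $\pair ts\mapsto t$ and $t\mapsto\pair t0$ convert between $\nu'_w(p)$ and $\nu_w(p)$. By induction on $\varphi$, they lift to programs converting between $\sem\varphi_{\nu'_w}$ and $\sem\varphi_{\nu_w}$, independently of $w$. Composing with $e'$ gives $e$.
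\end{proof}

\subsection{Proofs from Section~\ref{sec:rules}}

\begin{proof}[Proof of Lemma~\ref{lem:chase}]
Given a refutation and a model, map the elements of $D_0$ to arbitrary numbers. The generating rules let us extend the map along the refutation so that every fact is true in the model. The constraint matching $D_n$ is then false in the model, which is a contradiction.

Suppose that there is no refutation. Starting from $D_0$, apply generating rules in a computable order such that every match that arises is eventually used. Name distinct elements by distinct numbers, and let $R^\Mod$ consist of the tuples for which a fact with symbol $R$ is eventually added. These relations are recursively enumerable.

Every constraint holds, since otherwise a finite initial part of the process would be a refutation. Consider a generating rule $(I,m,A,B)$ and numbers satisfying $A$. The numbers at the sorts in $\srt(A)$ name elements. Together with the elements of $D_0$ at the sorts in $I\setminus\srt(A)$, they give a match at some stage. When this match is used, it supplies a witness for $B$, because $B$ mentions no sort in $I\setminus\srt(A)$.
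\end{proof}

\subsection{Proofs from Section~\ref{sec:corr}}

\begin{proof}[Proof of Lemma~\ref{lem:invariants}]
Both parts are proved by downward induction on $i$, for all assignments at once.

\medskip\noindent\underline{Correctness.}
Let the valuation have mode $\ell$. We begin with an observation about the rule $\rho$ matched in $D_i$, where $I=\srt(A)$ if $\rho$ is a constraint.
\begin{equation}\label{eq:premises}
\text{If $\ell\notin I$, or if $\ell\in I$ and $\gamma$ fits $x_\ell$, then $\gamma(A)$ realizes $A^*$.}
\end{equation}
Indeed, consider a symbol $R$ in $A$. If $\ell\notin\srt(R)$, every number realizes $R^*$. If $\ell\in\srt(R)$, then $\ell\in I$ and the matched fact contains $x_\ell$, so its number realizes $R^*$ because $\gamma$ fits $x_\ell$.

Let $i=n$, and suppose that $V_n(\gamma)=x_k$ and that $\gamma$ fits $x_k$. Then $k=\ell$. By~\eqref{eq:premises}, $h_\rho\cdot\gamma(A)$ realizes $\No_I$, so its tag is not $\ell$. But its tag is $k$, a contradiction.

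Let $i<n$ and $\rho=(I,m,A,B)$. We claim:
\begin{equation}\label{eq:callback}
\text{If $\ell=m$, or if $\ell\in I$ and $\gamma$ fits $x_\ell$, then $f_\gamma$ realizes $B^*\to\No_{I\cup\{m\}}$.}
\end{equation}
Let $b$ realize $B^*$. Then $\gamma b$ fits $x_\ell$. The new facts receive realizers from $b$. The old facts containing $x_\ell$ receive realizers by assumption when $\ell\in I$, and there are no such facts when $\ell=m$. By the induction hypothesis, $V_{i+1}(\gamma b)$ is not $x_\ell$, so branch (f1) cannot output the tag $\ell$. By (M1), branch (f2) produces an output, and its tag is not $\ell$. Hence $f_\gamma\cdot b$ is defined and has a tag in $I\cup\{m\}$ other than $\ell$. This proves~\eqref{eq:callback}.

Now consider the ways in which $V_i(\gamma)$ can return.
\begin{itemize}
\item \emph{The call returns $x_k$ with $k\in I$.} Suppose that $\gamma$ fits $x_k$, so that $k=\ell$. By~\eqref{eq:premises} and~\eqref{eq:callback}, the result of $h_\rho$ realizes $\No_I\vee(p_m\to z)$. Its tag is $\ell$, so $\neg p_\ell$ has a realizer. This is impossible in mode $\ell$.
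\item \emph{The call returns a final answer $\pair mu$.} If $\ell\neq m$, it realizes $\Goal$ by (M3). If $\ell=m$, then $\ell\notin I$, so~\eqref{eq:premises} and~\eqref{eq:callback} both apply. Hence $u$ realizes $p_m\to z$, and $\pair mu$ realizes $\Goal$.
\item \emph{The search returns $V_{i+1}(\gamma b)$ for some $b$.} If this is a final answer, the induction hypothesis applies directly. Otherwise it is an element $x$ that is not local, and $\gamma b$ does not fit $x$. None of the new facts contains $x$, so $\gamma$ does not fit $x$ either.
\end{itemize}

\medskip\noindent\underline{Termination.}
Let the valuation be quiet, and let $\gamma$ give a realizer to every fact. Then $\gamma(A)$ realizes $A^*$. For $i=n$, it follows that $h_\rho\cdot\gamma(A)$ is defined and has a tag in $\srt(A)$.

Let $i<n$. If the search produces an output, $V_i(\gamma)$ is defined. Suppose that it does not, and let $b$ realize $B^*$. By the induction hypothesis $V_{i+1}(\gamma b)$ is defined, and it is local because the search produces nothing. So branch (f1) produces an output, and $f_\gamma\cdot b$ is defined. Whichever branch wins, the result has a tag in $I\cup\{m\}$, so it realizes $\No_{I\cup\{m\}}$ by (M4). Thus $f_\gamma$ realizes $B^*\to\No_{I\cup\{m\}}$. Consequently $h_\rho\cdot\pair{\gamma(A)}{f_\gamma}$ is defined and has an allowed tag, and the call produces an output.
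\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sound}]
The diagram $D_0$ has no facts, so its only assignment is the empty one, $\varepsilon$. Given $\esc$ and the $h_\rho$, the realizer races two branches.
\begin{enumerate}
\item Compute $\esc\cdot0$. If it has tag $\ell$, output $\pair k0$ for the least $k\in\Lambda$ other than $\ell$.
\item Compute $V_0(\varepsilon)$. If it is an element of sort $k$, output $\pair k0$. If it is a final answer, output it.
\end{enumerate}
This program does not depend on the valuation. Fix a valuation under which its inputs realize the hypotheses.

If the valuation is quiet, the second branch produces an output by Lemma~\ref{lem:invariants}. The output of either branch realizes $\Goal$ by (M4).

Otherwise the valuation has a mode $\ell$. The first branch then produces an output, which realizes $\Goal$ by (M1) and (M3). It remains to check any output of the second branch. A final answer realizes $\Goal$ by Lemma~\ref{lem:invariants}. If $V_0(\varepsilon)$ is an element of sort $k$, then $\varepsilon$ does not fit it. Since there are no facts, this means that $k\neq\ell$, and so $\pair k0$ realizes $\Goal$.
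\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:opponent}]
If $w$ selects no sort, then $\neg O_\emptyset$ is empty and every number realizes $\Esc$. If $w$ selects $\ell$, then $\pair\ell0$ realizes $\bigvee_kO_{\{k\}}$. So $\esc^w$ realizes $\Esc$ in both cases. Now fix a rule $\rho$, and suppose that the input of $h_\rho^w$ realizes the antecedent of $H_\rho$.

\medskip\noindent\underline{The quiet case.}
Here every $O_I$ is $\N$, and $\nu_w(r_R)=R^\Mod$. So step~1 terminates. If step~2 produces no output, the tuples satisfy $A$ in $\Mod$. Since $\Mod$ is a model, $\rho$ is then a generating rule, and the search in step~3 succeeds. The tuple $b$ realizes $B^*$, so $f\cdot b$ is defined and has a tag in $I\cup\{m\}$. Thus the main branch produces an output, and it realizes the conclusion by (M4).

\medskip\noindent\underline{The case of mode $\ell$.}
Write $d=d(w)$. The escape branch produces an output, so $h_\rho^w$ halts. By (M3), any output with a tag other than $\ell$ realizes the conclusion. It remains to consider an output of the main branch with tag $\ell$.

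For each $R$ in $A$ with $\ell\in\srt(R)$, the guard $O_{\srt(R)}$ is $\N$. So the tuple read in step~1 lies in $\nu_w(r_R)$, and its component at $\ell$ is $d$. Hence step~2 does not output the tag $\ell$, and the output comes from step~4. Moreover, $d_\ell=d$ if $\ell\in\srt(A)$.

The tuples in $b$ belong to the relations of $\Mod$. So $b$ realizes $B^*$ provided that $\ell\notin\srt(B)$ or $d_\ell=d$. If $b$ realizes $B^*$, then $f\cdot b$ realizes $\No_{I\cup\{m\}}$ and its tag is not $\ell$. But step~4 copies the tag of $f\cdot b$, which is therefore $\ell$. We conclude that $\ell\in\srt(B)$ and $d_\ell\neq d$.

Since $\srt(B)\subseteq\srt(A)\cup\{m\}$, it follows that $\ell=m$ and $d_m\neq d$. So $d_m\in\nu_w(z)$, and the constant function with value $d_m$ realizes $p_m\to z$. The output $\pair mu$ therefore realizes the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
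Suppose that $\varphi_\Theta\in\Lr$. The family $(\nu_w)_w$ is arithmetical, so Lemma~\ref{lem:arith} gives $e$ with $e\cdot w\in\sem{\varphi_\Theta}_{\nu_w}$ for all $w$. Let $h(w)$ be the tuple consisting of $\esc^w$ and the $h^w_\rho$. By Lemma~\ref{lem:opponent},
\[
g(w)=(e\cdot w)\cdot h(w)
\]
is defined for every $w$ and realizes $\Goal$ under $\nu_w$. Write $g(w)=\pair{\ell(w)}{u(w)}$, where $\ell(w)\in\Lambda$.

By the recursion theorem, there is $w$ such that $w\cdot0=\ell(w)$ and $w\cdot1\simeq u(w)\cdot0$, where $\simeq$ means that either side is defined exactly when the other is, with the same value. This $w$ selects $\ell(w)$, so $\nu_w(p_{\ell(w)})=\N$. As $u(w)$ realizes $p_{\ell(w)}\to z$, the value $u(w)\cdot0$ is defined and belongs to $\nu_w(z)=\N\setminus\{d(w)\}$. But $d(w)=w\cdot1=u(w)\cdot0$, a contradiction.
\end{proof}

\subsection{Proofs from Section~\ref{sec:undec}}

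\begin{proof}[Proof of Lemma~\ref{lem:machine}]
Suppose that $M$ halts. We build diagrams along its run, maintaining the following invariant. When the configuration is $(q,n,k)$, the diagram contains:
\begin{itemize}
\item elements $u_0,\dots,u_n$, where $u_t$ has sort $a_{t\bmod2}$, with the fact $Z^a(u_0)$ and, for $t<n$, the fact $S^a_{t\bmod 2}$ between $u_t$ and $u_{t+1}$;
\item elements $v_0,\dots,v_k$ with the corresponding facts for $b$;
\item the fact $C_q^{ij}(u_n,v_k)$, where $i=n\bmod 2$ and $j=k\bmod 2$.
\end{itemize}
The two start rules establish the invariant for $(q_0,0,0)$. An increment of $a$ extends the first chain by the fresh element. A test of $a$ with $n>0$ uses the fact between $u_{n-1}$ and $u_n$, and drops $u_n$ from the chain. A test with $n=0$ uses $Z^a(u_0)$. Instructions on $b$ are symmetric. When the run reaches $q_h$, a constraint matches.

Suppose that $M$ does not halt. Interpret $Z^a$ and $Z^b$ by $\{0\}$. Interpret $S^a_i$ by the condition $x_{a_{\bar\imath}}=x_{a_i}+1$, and likewise $S^b_j$. Interpret $C_q^{ij}$ by the set of pairs $(n,k)$ such that the run reaches $(q,n,k)$. These relations are recursively enumerable. The generating rules hold because they follow the instructions of $M$, and the constraints hold because $q_h$ is never reached.
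\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MA}]
Write $x\mathbin{\mathsf r}F$ for formalized realizability. We use the following facts from~\cite[\S3.2]{Troelstra}:
\begin{enumerate}
\item $x\mathbin{\mathsf r}F$ is equivalent in $\HA$ to an almost negative formula;
\item $\HA+\ECT$ proves $F\leftrightarrow\exists x.\,x\mathbin{\mathsf r}F$;
\item every sentence provable in $\MA$ is realizable.
\end{enumerate}
Using $\MP$, every almost negative formula is equivalent to a negative one. By the G\"odel--Gentzen translation, Peano arithmetic $\PA$ is conservative over $\HA$ for negative formulas. So by~(1), if $\PA$ proves $e\mathbin{\mathsf r}F$ for a numeral $e$, then $\HA+\MP$ proves it. By~(2), $\MA$ then proves $F$.

Let $\Theta$ have a refutation, let $e$ be the realizer of Theorem~\ref{thm:sound}, and let $F$ be an arithmetical instance of $\varphi_\Theta$. The valuation associated with $F$ is defined by fixed formulas of arithmetic, with the free variables of $F$ as parameters. For each of the finitely many indices $i$, the two assertions of Lemma~\ref{lem:invariants} are therefore formulas of arithmetic. The proof derives the assertions for $i$ from those for $i+1$ using only classical logic and elementary properties of programs, and the same is true of the proof of Theorem~\ref{thm:sound}. Hence $\PA$ proves $e\mathbin{\mathsf r}F$, and so $\MA$ proves $F$.

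It follows that the propositional logic of $T$ contains $\varphi_{\Theta_M}$ whenever $M$ halts. It is contained in $\Lr$ by the assumption on $T$, so it does not contain $\varphi_{\Theta_M}$ when $M$ does not halt. By~(3), the theory $\MA$ itself satisfies the assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cores}]
For $K_1^X$, read every program in Section~\ref{sec:corr} as having the oracle $X$. Races, the $s$-$m$-$n$ theorem and the recursion theorem all relativize, so the proofs are unchanged. In the proof of completeness, a uniform realizer takes the place of $e\cdot w$.

For $K_2$, a tagged pair $\pair ku$ is the function whose first value is $k$ and whose tail is $u$. We use two standard properties~\cite{KV,vanOosten}. Each value of an application is computed from finitely many values of its two arguments. Also, every operation given by an oracle program with parameters has a code, which is a total function computable from the parameters.

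\medskip\noindent\underline{Soundness.}
We make two changes to Definition~\ref{def:verdict}. First, the procedures read only the tag of the result of an application. When the call (V1) reads the tag $m$, its final answer is $\pair mu$, where $u$ is a code for the operation that recomputes the result of $h_\rho$ and applies its tail to the argument. This code is total even if that result is not. It realizes $p_m\to z$ whenever the tail does. Second, the search (V2) ranges over the eventually zero functions $b$.

The proof of correctness applies to arbitrary assignments, so it is unaffected. For termination, note that a halting computation of $V_{i+1}(\gamma b)$ reads only finitely many values of $b$ to determine which element it returns, or that it returns a final answer. So if some $b$ gives a verdict that is not local, then some eventually zero $b$ does. This is the only property of the search used in the proof. The resulting realizer of $\varphi_\Theta$ is computable.

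\medskip\noindent\underline{Completeness.}
Suppose that $\Theta$ has an enumerable model and that $e\in\N^\N$ realizes $\varphi_\Theta$ under every valuation. Let $w$ range over indices of programs with oracle $e$. Define $\nu_w$ as before, replacing each set of numbers by the set of functions whose first value lies in it. The programs of Definition~\ref{def:opponent} now read the first values of their calls, and return constant functions in place of numbers. They have codes computable from $e$ and $w$, and the proof of Lemma~\ref{lem:opponent} is unchanged.

So $e\cdot h(w)=\pair{\ell(w)}{u(w)}$ realizes $\Goal$ under $\nu_w$ for every $w$. By the recursion theorem relative to $e$, choose $w$ that returns $\ell(w)$ on input $0$, and on input $1$ returns the first value of $u(w)$ applied to the zero function. That value must differ from $d(w)$ and is equal to it, as in the proof of Theorem~\ref{thm:complete}.

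In each case, undecidability follows from Lemmas~\ref{lem:chase} and~\ref{lem:machine}.
\end{proof}

\end{document}
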